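# Discontinuous Loops and the Kuniba–Nakanishi–Suzuki Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We express the images of the Kirillov–Reshetikhin characters in the fusion rings of a simple Lie algebra in terms of positive energy representations, and show that they are positive, symmetric and periodic. This proves the conjecture of Kuniba, Nakanishi and Suzuki on quantum dimensions, and its refinement by Lee, in all types and at all levels.

## 1. Introduction

Let $G$ be a connected, simply connected and simple complex Lie group with Lie algebra $\mathfrak g$, simple roots $\alpha_1,\dots,\alpha_r$ and dual Coxeter number $h^\vee$. Normalise the invariant form so that long roots have squared length $2$, and set $t_a=2/\langle\alpha_a,\alpha_a\rangle$ and $C_{ab}=\langle\alpha_a^\vee,\alpha_b\rangle$. The Kirillov–Reshetikhin modules of the quantum affine algebra of $\mathfrak g$ are labelled by a node $a$ and an integer $m\ge0$. Their characters $Q^{(a)}_m$ lie in the representation ring $R(G)$ and, by theorems of Nakajima and Hernandez [Nak, He], satisfy the $Q$-system

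$$\big(Q^{(a)}_m\big)^2=Q^{(a)}_{m-1}Q^{(a)}_{m+1}+\prod_{b:\,C_{ab}<0}\ \prod_{j=0}^{|C_{ab}|-1}Q^{(b)}_{\lfloor(|C_{ba}|m+j)/|C_{ab}|\rfloor}\qquad(m\geq1).\tag{1.1}$$

Fix a level $\ell\ge1$ and let $\rho$ be the half-sum of the positive roots. The value $D^{(a)}_m$ of $Q^{(a)}_m$ at $\exp\big(2\pi i\rho/(\ell+h^\vee)\big)$ is called its quantum dimension. A conjecture originating in [Ki, Kun], and stated by Kuniba, Nakanishi and Suzuki as [KNS, conj. 14.2], asserts that

$$\begin{aligned}D^{(a)}_m&=D^{(a)}_{t_a\ell-m}&&\text{for }0\le m\le t_a\ell,\\ D^{(a)}_m&<D^{(a)}_{m+1}&&\text{for }0\le m<\lfloor t_a\ell/2\rfloor,\\ D^{(a)}_m&=0&&\text{for }t_a\ell<m<t_a(\ell+h^\vee).\end{aligned}\tag{1.2}$$

In particular, the $D^{(a)}_m$ should form a positive solution of the level $\ell$ restricted $Q$-system. This consists of the equations (1.1) for $m<t_a\ell$, with boundary values $1$ at $m=0$ and $m=t_a\ell$.

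Type $A$ is elementary, and the other classical types were treated by Lee [Le1, Le2]. Gleitz [Gl] settled $E_6$. In types $E_7$ and $E_8$ she obtained the restricted system, and positivity at some of the nodes. Lee also conjectured that (1.2) comes from positivity and periodicity properties of the images of the $Q^{(a)}_m$ in the level $\ell$ fusion ring, and verified these in some cases [Le2]. These works rely on explicit decompositions of $Q^{(a)}_m$ into irreducible characters. The highest weights which occur may lie outside the level $\ell$ alcove, so that large cancellations must be controlled. To our knowledge, (1.2) has remained open for $E_7$, $E_8$, $F_4$ and $G_2$.

We prove both conjectures for every $\mathfrak g$, by a uniform argument which uses no such decomposition. The guiding idea is taken from Toledano Laredo's study of loop groups of non-simply connected groups [TL]. A coweight $\lambda$ defines a loop in the adjoint group, or *discontinuous loop* in $G$. Conjugation by it permutes the level $\ell$ positive energy representations $\mathcal H_\mu$ according to the action of the centre on the alcove, and shifts weights by $\ell\lambda$. We show that the fusion multiplicities of $Q^{(a)}_m$ count the vectors in $\mathcal H_\mu$ which are eigenvectors for the intersection of the current algebra with its conjugate by such a loop. Conjugation exchanges the two algebras being intersected, and this is the symmetry $m\leftrightarrow t_a\ell-m$.

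Section 2 recalls the fusion ring and the results we need from [TL].

In section 3, we attach to any non-zero dominant coweight $\lambda$ a family of modules $E_\lambda(s)$, with $s$ rational. They are dual to spaces of sections on the orbit of the corresponding discontinuous loop in the affine Grassmannian, and fundamental coweights give the Kirillov–Reshetikhin modules. For integral $s$ this is the known realisation of the latter as Demazure modules [FL]. Fractional $s$, which is needed at short roots, leads to reflexive sheaves. The periodicity of the characters is proved in this section. For $GL_n$, the $Q$-system has been related to coherent sheaves on the Grassmannian by Cautis and Williams [CW].

Section 4 computes the fusion multiplicities of $E_\lambda(s)$. We use the description of the fusion ring by holomorphic induction [Te, Ku2], and show that the higher induced modules vanish. Related results for $\mathfrak{sl}_2$ are in [FJKLM]. For integral $s$, the positivity of the multiplicities can also be extracted from the decomposition theorem for Demazure crystals [LLM, Jo].

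In section 5, we apply conjugation by discontinuous loops to the multiplicity spaces. Section 6 collects the main results. They hold for all non-zero dominant coweights, and so contain more than was conjectured.

*Remark.* In physical terms, the positive solution of the restricted $Q$-system governs the high temperature limit of the thermodynamic Bethe ansatz for level $\ell$ RSOS models. It supplies the arguments of the dilogarithm identities for their central charges [KNS]. Our results identify this solution for all $\mathfrak g$.

## 2. The fusion ring and the centre of $G$

We fix notation and describe the action of the centre on the fusion ring. Let $T\subset G$ be a maximal torus with Lie algebra $\mathfrak t$, Weyl group $W$ and highest root $\theta$. The invariant form identifies $\mathfrak t$ with $\mathfrak t^*$. The coroot, coweight and weight lattices then satisfy $\Lambda_R^\vee\subseteq\Lambda_W^\vee\subseteq\Lambda_W$, and the fundamental coweights and weights are related by $\lambda_a^\vee=t_a\lambda_a$. Since the Killing form is $2h^\vee\langle\cdot,\cdot\rangle$,

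$$\sum_{\alpha>0}\langle\nu,\alpha\rangle\,\alpha=h^\vee\nu\qquad\text{for all }\nu\in\mathfrak t.\tag{2.1}$$

We write $V_\nu$ for the irreducible $G$-module of highest weight $\nu$, and $\nu^*$ for the highest weight of its dual.

### 2.1. The fusion ring

Let $\widehat{\mathfrak g}=\mathfrak g[u,u^{-1}]\oplus\mathbb CK$ be the affine Lie algebra. With $x(n)=x\otimes u^n$, its bracket is

$$[x(n),y(m)]=[x,y](n+m)+n\delta_{n+m,0}\langle x,y\rangle K.$$

Its irreducible integrable highest weight modules $\mathcal H_\mu$ of level $\ell$ are labelled by the alcove

$$\mathcal A_\ell=\{\mu\in\Lambda_W\mid\mu\text{ dominant},\ \langle\mu,\theta\rangle\le\ell\}.$$

They are the spaces of finite energy vectors in the irreducible positive energy representations of the loop group of the compact form of $G$.

Set $\kappa=\ell+h^\vee$ and $W_\kappa=W\ltimes\kappa\Lambda_R^\vee$. The fusion ring $R_\ell$ has a $\mathbb Z$-basis $[\mu]$, $\mu\in\mathcal A_\ell$, and is a quotient of $R(G)$ through the Kac–Walton map

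$$\pi_\ell(\operatorname{ch}V_\nu)=\begin{cases}\det(w)\,[\mu]&\text{if }\nu+\rho=w(\mu+\rho)\text{ with }w\in W_\kappa,\ \mu\in\mathcal A_\ell,\\0&\text{if there is no such pair.}\end{cases}\tag{2.1.1}$$

The kernel of $\pi_\ell$ consists of the characters which vanish at all the regular elements

$$y_\mu=\exp\big(2\pi i(\mu+\rho)/\kappa\big)\in T,\qquad\mu\in\mathcal A_\ell$$

(see [Ku2, ch. 4]). We therefore regard $R_\ell$ as a ring of functions on the $y_\mu$. The involution $[\mu]^*=[\mu^*]$ is complex conjugation. The quantum dimension is the value at $y_0$, and $[\mu](y_0)>0$ for all $\mu\in\mathcal A_\ell$.

### 2.2. Conjugation by discontinuous loops

Identify the centre of $G$ with $Z=\Lambda_W^\vee/\Lambda_R^\vee$, written multiplicatively, and let $z_\nu$ be the class of $\nu$. Each non-trivial class contains a unique minuscule coweight $\lambda_j^\vee$. It acts on $\mathcal A_\ell$ by

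$$\mu\mapsto\ell\lambda_j^\vee+w_j\mu,$$

where $w_j\in W$ permutes $\{-\theta,\alpha_1,\dots,\alpha_r\}$ and takes $-\theta$ to $\alpha_j$ [TL, §4.1]. We extend this action linearly to $R_\ell$.

For $\nu\in\Lambda_W^\vee$, let $\zeta_\nu=u^{-\nu}$ be the corresponding loop in the adjoint group. Choose root vectors $e_\alpha$. If $(\pi,\mathcal H)$ is a $\widehat{\mathfrak g}$-module of level $\ell$, its conjugate $\zeta_{\nu*}\mathcal H$ is the same vector space with the action

$$e_\alpha(n)\mapsto\pi\big(e_\alpha(n+\langle\nu,\alpha\rangle)\big),\qquad h(n)\mapsto\pi(h(n))+\ell\,\delta_{n,0}\langle\nu,h\rangle\quad(h\in\mathfrak t).\tag{2.2.1}$$

**Theorem 2.2.1** ([TL, §4.3]). *For $\nu\in\Lambda_W^\vee$ and $\mu\in\mathcal A_\ell$, one has $\zeta_{\nu*}\mathcal H_\mu\cong\mathcal H_{z_\nu\mu}$.*

We also need the well-known description of this action in terms of functions.

**Lemma 2.2.2.** *For $f\in R_\ell$, $\nu\in\Lambda_W^\vee$ and $\mu\in\mathcal A_\ell$,*

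$$(z_\nu f)(y_\mu)=e^{2\pi i\langle\nu,\mu\rangle}f(y_\mu).$$

*In particular, $(z^{-1}f)^*=zf^*$ for $z\in Z$, and $Z$ preserves quantum dimensions.*

*Proof.* We may assume that $\nu=\lambda_j^\vee$ is minuscule and that $f=[\eta]$. The weight $\rho$ is the only one in the interior of the level $h^\vee$ alcove, so $\rho=h^\vee\nu+w_j\rho$. Hence $z_\nu\eta+\rho=\kappa\nu+w_j(\eta+\rho)$.

Since $w\nu-\nu\in\Lambda_R^\vee$, we have $e^{\kappa w\nu}(y_\mu)=e^{2\pi i\langle\nu,\mu+\rho\rangle}$ for every $w\in W$. Weyl's character formula now gives the claim up to the factor $\det(w_j)e^{2\pi i\langle\nu,\rho\rangle}=\pm1$. Taking $\mu=0$ shows that this factor is positive. ◊

## 3. The modules $E_\lambda(s)$

In this section we construct the modules $E_\lambda(s)$, show that they include the Kirillov–Reshetikhin modules, and study the dependence of their characters on $s$.

### 3.1. Orbits of discontinuous loops

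The geometric facts recalled here may be found in [Ku1, ch. 7, 8] and [Zh].

Let $\mathrm{Gr}=G_{\rm ad}((u))/G_{\rm ad}[[u]]$ be the affine Grassmannian of the adjoint group. Its components $\mathrm{Gr}_z$ are labelled by $z\in Z$. Each is a partial flag variety of the central extension $\widehat G$ of $G((u))$ by $\mathbb C^\times$.

The component $\mathrm{Gr}_z$ embeds equivariantly in the projective space of the level one module $\mathcal H_{z\cdot0}$. The point $\zeta_\nu\in\mathrm{Gr}_{z_\nu}$ goes to the line spanned by the vacuum vector of $\zeta_{\nu*}\mathcal H_0$. Let $\mathcal L$ be the line bundle on $\mathrm{Gr}$ obtained by restricting $\mathcal O(1)$. By (2.2.1),

$$T\text{ acts on the fibre of }\mathcal L^{-1}\text{ at }\zeta_\nu\text{ by the character }e^\nu.\tag{3.1.1}$$

The intersection of $\mathfrak g[u]$ with its conjugate by $\zeta_\nu$ is

$$\mathfrak s_\nu=\mathfrak t[u]\oplus\operatorname{span}\{e_\alpha(n)\mid n\ge0\text{ and }n\ge-\langle\nu,\alpha\rangle\}.\tag{3.1.2}$$

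For a dominant coweight $\lambda$, let $O_\lambda$ be the $G[[u]]$-orbit of $\zeta_\lambda$ and $X_\lambda$ its closure. We use the following properties.

(a) The stabiliser $S_\lambda\subset G[[u]]$ of $\zeta_\lambda$ is connected, and its Lie algebra is the completion of $\mathfrak s_\lambda$. It is the semidirect product of the centraliser of $\lambda$ in $G$ with a pro-unipotent group.

(b) $X_\lambda$ is a normal projective variety of dimension $2\langle\lambda,\rho\rangle$ with rational singularities. The complement of $O_\lambda$ has codimension at least two.

(c) $X_\lambda$ is paved by Iwahori orbits, one through each $\zeta_\nu$ with $\nu$ in a finite $W$-stable set $\Pi(\lambda)\subset\lambda+\Lambda_R^\vee$. Each of them is $T$-isomorphic to a vector space whose weights are roots of $G$.

(d) The $X_\beta$, with $\beta\in\Lambda_R^\vee$ dominant, form a directed family which exhausts the identity component.

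The next fact is also known. We include its proof because the equivariance matters below.

**Lemma 3.1.1.** *The canonical sheaf of $X_\lambda$ is $G[[u]]$-equivariantly isomorphic to $\mathcal L^{-h^\vee}$.*

*Proof.* By (3.1.2), the cotangent space of $O_\lambda$ at $\zeta_\lambda$ has as weights the positive roots $\alpha$, with multiplicities $\langle\lambda,\alpha\rangle$. By (2.1), their sum is $h^\vee\lambda$. An equivariant line bundle on $O_\lambda$ is determined by a character of $S_\lambda$, and hence by a character of $T$. Thus (3.1.1) gives the isomorphism over $O_\lambda$. It extends to $X_\lambda$ by (b), since both sheaves are reflexive. ◊

A normal variety with rational singularities and invertible canonical sheaf has canonical singularities [KM, cor. 5.24]. The following form of the Kawamata–Viehweg theorem therefore applies to $X_\lambda$.

**Theorem 3.1.2** ([KMM, thm. 1-2-5, rem. 1-2-6]). *Let $X$ be a complex projective variety with canonical singularities, and $D$ a $\mathbb Q$-Cartier integral Weil divisor such that $D-K_X$ is nef and big. Then $H^i(X,\mathcal O(D))=0$ for $i>0$.*

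### 3.2. Construction of $E_\lambda(s)$

From now on, $\lambda$ is a non-zero dominant coweight. Set

$$\Sigma_\lambda=\{s\in\mathbb Q\mid s\lambda\in\Lambda_W\}.$$

This is a cyclic group containing $\mathbb Z$. It equals $t_a^{-1}\mathbb Z$ when $\lambda=\lambda_a^\vee$.

By (a), if $s\in\Sigma_\lambda$ then $e^{s\lambda}$ extends to a character of $S_\lambda$. Consider the line bundle on $O_\lambda$ whose sections are the functions $f$ on $G[[u]]$ satisfying $f(gp)=e^{s\lambda}(p)f(g)$ for $p\in S_\lambda$. Let $\mathcal F_s$ be its direct image on $X_\lambda$. By (b), this is a reflexive sheaf of rank one. It is equivariant under $G[[u]]$ and under loop rotations, and (3.1.1) gives

$$\mathcal F_0=\mathcal O,\qquad\mathcal F_{s+n}=\mathcal F_s\otimes\mathcal L^n\quad(n\in\mathbb Z).\tag{3.2.1}$$

If $ns\in\mathbb Z$, the $n$-th reflexive power of $\mathcal F_s$ is $\mathcal L^{ns}$. Thus $\mathcal F_s$ is the sheaf of a $\mathbb Q$-Cartier Weil divisor of class $sL$, where $L=c_1(\mathcal L)$. Define

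$$E_\lambda(s)=H^0(X_\lambda,\mathcal F_s)^*,\qquad Q_\lambda(s)=\sum_i(-1)^i\operatorname{ch}H^i(X_\lambda,\mathcal F_s)^*\in R(G).$$

Call a $\mathfrak g[u]$-module *rational* if it is a union of finite-dimensional submodules, each killed by $u^N\mathfrak g[u]$ for some $N$. These are the same as rational $G[[u]]$-modules. Every $\mathcal H_\mu$ is rational, and $E_\lambda(s)$ is rational, finite-dimensional and graded.

For a coweight $\nu$ and a weight $\xi$, let $M^{\nu,\xi}$ be the space of vectors of weight $\xi$ in $M$ which are killed by $u\mathfrak t[u]$ and by all the root vectors in $\mathfrak s_\nu$.

**Lemma 3.2.1.** *For any rational module $M$, there is a natural isomorphism*

$$\operatorname{Hom}_{\mathfrak g[u]}(E_\lambda(s),M)\cong M^{\lambda,s\lambda}.$$

*Proof.* We may assume that $M$ is finite-dimensional. The left-hand side is then $\operatorname{Hom}_{G[[u]]}(M^*,H^0(O_\lambda,\mathcal F_s))$. By Frobenius reciprocity, this is the space of $v\in M$ on which $S_\lambda$ acts by $e^{s\lambda}$, the map attached to $v$ being $\phi\mapsto(g\mapsto\phi(gv))$. Since $S_\lambda$ is connected, this space is $M^{\lambda,s\lambda}$. ◊

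To compare $E_\lambda(s)$ with Kirillov–Reshetikhin modules, we use the following result. It combines [Ch], [AK] and [DK] with [Nak, He]; see also [Nao].

**Theorem 3.2.2.** *Let $KR^{(a)}_m$ be the $\mathfrak g[u]$-module generated by a vector $v$ of weight $m\lambda_a$, subject to the relations*

$$\mathfrak n_+[u]\,v=u\mathfrak t[u]\,v=0,\qquad e_{-\alpha_b}(0)v=0\ \ (b\ne a),\qquad e_{-\alpha_a}(1)v=e_{-\alpha_a}(0)^{m+1}v=0,$$

*where $\mathfrak n_+$ is spanned by the positive root vectors. Then $KR^{(a)}_m$ is graded and finite-dimensional, and its character is $Q^{(a)}_m$.*

**Corollary 3.2.3.** *For $m\ge0$, one has $E_{\lambda_a^\vee}(m/t_a)\cong KR^{(a)}_m$.*

*Proof.* A negative root vector $e_{-\alpha}$ is an iterated bracket of the $e_{-\alpha_b}$ in which $e_{-\alpha_a}$ occurs $\langle\lambda_a^\vee,\alpha\rangle$ times. Hence $\mathfrak s_{\lambda_a^\vee}$ is generated by $\mathfrak n_+[u]$, $\mathfrak t[u]$, $e_{-\alpha_a}(1)$ and the $e_{-\alpha_b}(0)$ with $b\ne a$.

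In a rational module, the relation $e_{-\alpha_a}(0)^{m+1}v=0$ follows from the others. Both modules therefore represent the functor $M\mapsto M^{\lambda_a^\vee,\,m\lambda_a}$ on rational modules. ◊

### 3.3. Vanishing and periodicity

**Proposition 3.3.1.** *Let $s\in\Sigma_\lambda$.*

1. *If $s>-h^\vee$, then $H^i(X_\lambda,\mathcal F_s)=0$ for $i>0$, so that $Q_\lambda(s)=\operatorname{ch}E_\lambda(s)$.*
2. *If $-h^\vee<s<0$, then $Q_\lambda(s)=0$.*
3. *Let $A$ be the ring obtained from $R(T)$ by inverting $1-e^\alpha$ for all roots $\alpha$. There are elements $c_\nu(s)\in A$ such that*

$$Q_\lambda(s+n)=\sum_{\nu\in\Pi(\lambda)}c_\nu(s)\,e^{n\nu}\qquad\text{for all }n\in\mathbb Z.\tag{3.3.1}$$

*Proof.* (1) By lemma 3.1.1, $sL-K_{X_\lambda}=(s+h^\vee)L$ is ample, so theorem 3.1.2 applies.

(2) A non-zero section of $\mathcal F_s$ would have a power which is a non-zero section of a negative power of $\mathcal L$. This is impossible, since $\mathcal L$ is ample and $\dim X_\lambda>0$. Now use (1).

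(3) Let $K^T(X)$ denote the Grothendieck group of $T$-equivariant coherent sheaves on $X$; see [CG, ch. 5] for its basic properties. If $U$ is a cell of the paving (c), then $K^T(U)$ is generated over $R(T)$ by $[\mathcal O_U]$. By the Koszul resolution, the skyscraper sheaf at the origin of $U$ has class $[\mathcal O_U]$ times a product of factors $1-e^\alpha$.

The localisation sequence, applied one cell at a time, then shows that $A\otimes_{R(T)}K^T(X_\lambda)$ is spanned by the skyscraper sheaves at the points $\zeta_\nu$, $\nu\in\Pi(\lambda)$. Expand $[\mathcal F_s]$ in these, tensor with $\mathcal L^n$, and take the dual of the Euler characteristic. The result follows from (3.1.1) and (3.2.1). ◊

Write $\overline Q_\lambda(s)=\pi_\ell(Q_\lambda(s))$ and $\sigma_\lambda=(-1)^{2\langle\lambda,\rho\rangle}$.

**Corollary 3.3.2.** *For every $s\in\Sigma_\lambda$, one has $\overline Q_\lambda(s+\kappa)=\sigma_\lambda\,z_\lambda\overline Q_\lambda(s)$.*

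*Proof.* Since $y_\mu$ is regular, each $c_\nu(s)$ may be evaluated at it. All the $\nu\in\Pi(\lambda)$ have the same class in $Z$, so

$$e^{\kappa\nu}(y_\mu)=e^{2\pi i\langle\nu,\mu+\rho\rangle}=\sigma_\lambda\,e^{2\pi i\langle\lambda,\mu\rangle}$$

does not depend on $\nu$. Compare (3.3.1) for $n=\kappa$ and $n=0$, and apply lemma 2.2.2. ◊

## 4. The fusion multiplicities of $E_\lambda(s)$

The coefficients of $\overline Q_\lambda(s)$ are defined by the alternating sums (2.1.1). We show here that, for $0\le s\le\ell$, they are the dimensions of explicit subspaces of the $\mathcal H_\mu$.

### 4.1. Holomorphic induction

Let $M$ be a finite-dimensional graded $\mathfrak g[u]$-module. On the identity component $G((u))/G[[u]]$ of $\mathrm{Gr}$, consider the vector bundle

$$\mathcal V(M)=\mathcal L^\ell\otimes\big(G((u))\times^{G[[u]]}M^*\big),$$

and set

$$I_i(M)=\varinjlim_\beta\,H^i(X_\beta,\mathcal V(M))^*,$$

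with $\beta$ as in (d). The $I_i(M)$ are integrable $\widehat{\mathfrak g}$-modules of level $\ell$. A short exact sequence of modules $M$ gives a long exact sequence of the $I_i$, and $I_0$ is right exact.

Let $u\mathfrak g[u]$ act on $V_\nu$ by zero. The Borel–Weil–Bott theorem of Kumar and Mathieu [Ku1, §8.3] states that

$$I_i(V_\nu)=\begin{cases}\mathcal H_\mu&\text{if }\nu+\rho=w(\mu+\rho)\text{ with }\mu\in\mathcal A_\ell\text{ and }w\in W_\kappa\text{ of length }i,\\0&\text{otherwise.}\end{cases}\tag{4.1.1}$$

**Lemma 4.1.1.**

1. *Each $I_i(M)$ is a finite direct sum of modules $\mathcal H_\mu$, and almost all are zero. If $\mathcal H_\mu$ is identified with $[\mu]$, then $\sum_i(-1)^i[I_i(M)]=\pi_\ell(\operatorname{ch}M)$.*
2. *$\operatorname{Hom}_{\widehat{\mathfrak g}}(I_0(M),\mathcal H_\mu)\cong\operatorname{Hom}_{\mathfrak g[u]}(M,\mathcal H_\mu)$.*

*Proof.* (1) The graded composition factors of $M$ are of the form $V_\nu$. The claim follows from (4.1.1), (2.1.1), the long exact sequence, and the complete reducibility of integrable modules [Ka, thm. 10.7].

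(2) Evaluation of sections at the base point gives a natural $\mathfrak g[u]$-map $\iota:M\to I_0(M)$. We show that composition with $\iota$ is bijective.

Let $\phi:M\to\mathcal H_\mu$ be a $\mathfrak g[u]$-map. For $\xi\in\mathcal H_\mu^*$, the $M^*$-valued function $g\mapsto\xi(g\phi(\cdot))$ on $\widehat G$ is a section of $\mathcal V(M)$. As $g$ ranges over the preimage of $X_\beta$, the spaces $g\phi(M)$ span a finite-dimensional subspace of $\mathcal H_\mu$. Transposition therefore gives a $\widehat{\mathfrak g}$-map $I_0(M)\to\mathcal H_\mu$, and its composite with $\iota$ is $\phi$. This proves surjectivity.

For injectivity, it suffices to show that $\iota(M)$ generates $I_0(M)$. By right exactness, we may assume that $M=V_\nu$. If $\nu\notin\mathcal A_\ell$, then $I_0(M)=0$. Otherwise $I_0(M)=\mathcal H_\nu$ is irreducible, and $\iota\ne0$ because the inclusion $V_\nu\subset\mathcal H_\nu$ factors through it. ◊

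### 4.2. The multiplicity formula

**Theorem 4.2.1.** *If $s\in\Sigma_\lambda$ and $0\le s\le\ell$, then*

$$\overline Q_\lambda(s)=\sum_{\mu\in\mathcal A_\ell}\dim\mathcal H_\mu^{\lambda,s\lambda}\,[\mu].$$

We deduce this from the following vanishing result.

**Proposition 4.2.2.** *If $s\in\Sigma_\lambda$ and $0\le s\le\ell$, then $H^i(X_\beta,\mathcal V(E_\lambda(s)))=0$ for all $i>0$ and all dominant $\beta\in\Lambda_R^\vee$.*

*Proof (of theorem 4.2.1).* Put $M=E_\lambda(s)$. By proposition 3.3.1, $Q_\lambda(s)=\operatorname{ch}M$, and by proposition 4.2.2, $I_i(M)=0$ for $i>0$. Lemma 4.1.1 shows that the coefficient of $[\mu]$ in $\overline Q_\lambda(s)$ is $\dim\operatorname{Hom}_{\mathfrak g[u]}(M,\mathcal H_\mu)$. By lemma 3.2.1, this is $\dim\mathcal H_\mu^{\lambda,s\lambda}$. ◊

*Proof (of proposition 4.2.2).* Let $\widetilde X_\beta\subset G((u))$ be the preimage of $X_\beta$. Form the projective variety

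$$Y=\widetilde X_\beta\times^{G[[u]]}X_\lambda,$$

with the maps $p_1:Y\to X_\beta$ and $p_2:Y\to\mathrm{Gr}$ given by $p_1[g,x]=gG[[u]]$ and $p_2[g,x]=gx$.

The map $p_1$ is a Zariski locally trivial fibration with fibre $X_\lambda$. By (b) and lemma 3.1.1, $Y$ is locally a product of two normal varieties with rational singularities and invertible canonical sheaves. It has these properties itself, and so has canonical singularities.

A $G[[u]]$-equivariant sheaf $\mathcal F$ on $X_\lambda$ defines a sheaf $\widetilde{\mathcal F}$ on $Y$. The bundle $\mathcal L$ is $\widehat G$-equivariant, and the central $\mathbb C^\times$ acts on it by the same character over every component of $\mathrm{Gr}$. It follows that

$$p_2^*\mathcal L\cong p_1^*\mathcal L\otimes\widetilde{\mathcal L}.$$

Put $L_j=p_j^*L$, so that $\widetilde{\mathcal L}$ has class $L_2-L_1$. Applying lemma 3.1.1 to the base and the fibre of $p_1$ gives

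$$K_Y=-h^\vee L_1-h^\vee(L_2-L_1)=-h^\vee L_2.$$

Now consider $\mathcal G=p_1^*\mathcal L^\ell\otimes\widetilde{\mathcal F}_s$. Locally it is a flat pull-back of $\mathcal F_s$, so it is reflexive of rank one. It is therefore the sheaf of a Weil divisor $D$, which is $\mathbb Q$-Cartier of class $\ell L_1+s(L_2-L_1)$. Hence

$$D-K_Y\sim_{\mathbb Q}(\ell-s)L_1+(s+h^\vee)L_2.\tag{4.2.1}$$

Both $L_1$ and $L_2$ are nef. The image of $p_2$ is $G[[u]]$-stable and contains $\zeta_\beta\zeta_\lambda=\zeta_{\beta+\lambda}$. It thus contains $O_{\beta+\lambda}$, which has the same dimension as $Y$. So $p_2$ is generically finite and $L_2$ is big.

Since $0\le s\le\ell$, the class (4.2.1) is nef and big. Theorem 3.1.2 gives $H^i(Y,\mathcal G)=0$ for $i>0$.

Finally, local triviality and proposition 3.3.1 give $R^ip_{1*}\mathcal G=0$ for $i>0$, and $p_{1*}\mathcal G=\mathcal V(E_\lambda(s))$. The Leray spectral sequence completes the proof. ◊

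## 5. The action of discontinuous loops on the multiplicity spaces

We now show that the spaces in theorem 4.2.1 are symmetric under $s\mapsto\ell-s$, and that they do not all vanish.

**Proposition 5.1.** *For $s\in\Sigma_\lambda$ and $\mu\in\mathcal A_\ell$, there is an isomorphism*

$$\mathcal H_\mu^{\lambda,s\lambda}\cong\mathcal H_{\mu'}^{\lambda,(\ell-s)\lambda},\qquad\text{where }\mu'=(z_\lambda^{-1}\mu)^*.$$

*Proof.* Let $\mathcal K=\zeta_{-\lambda*}\mathcal H_\mu$, which has the same underlying vector space as $\mathcal H_\mu$. By (2.2.1), the element $e_\alpha(n)$ acts on $\mathcal K$ as $e_\alpha(n')$ does on $\mathcal H_\mu$, where $n'=n-\langle\lambda,\alpha\rangle$.

The conditions $n\ge0$ and $n\ge\langle\lambda,\alpha\rangle$ which define $\mathfrak s_{-\lambda}$ become $n'\ge-\langle\lambda,\alpha\rangle$ and $n'\ge0$. These are the conditions which define $\mathfrak s_\lambda$. The action of $u\mathfrak t[u]$ is unchanged, and weights are shifted by $-\ell\lambda$. Therefore

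$$\mathcal H_\mu^{\lambda,s\lambda}=\mathcal K^{-\lambda,\,(s-\ell)\lambda}.$$

By theorem 2.2.1, $\mathcal K\cong\mathcal H_{z_\lambda^{-1}\mu}$.

Extend the Chevalley involution of $\mathfrak g$ to $\widehat{\mathfrak g}$ by fixing $u$ and $K$. It exchanges $\mathfrak s_{-\lambda}$ with $\mathfrak s_\lambda$, changes the sign of weights, and turns $\mathcal H_\eta$ into $\mathcal H_{\eta^*}$. Twisting $\mathcal K$ by it gives the result. ◊

**Proposition 5.2.** *If $s\in\Sigma_\lambda$ and $0\le s\le\ell$, then $\mathcal H_\mu^{\lambda,s\lambda}\ne0$ for some $\mu\in\mathcal A_\ell$.*

*Proof.* Let $\mu$ be the point of $\mathcal A_\ell$ in the orbit of $s\lambda$ under $W\ltimes\ell\Lambda_R^\vee$. Translating the highest weight vector of $\mathcal H_\mu$ by the affine Weyl group gives an extremal vector $v$ of weight $s\lambda$. Such a vector is killed by $u\mathfrak t[u]$, and by $e_\alpha(n)$ whenever

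$$s\langle\lambda,\alpha\rangle+n\ell\ge0.$$

The left-hand side equals $(\ell-s)\,n+s\,(n+\langle\lambda,\alpha\rangle)$. By (3.1.2), it is non-negative when $e_\alpha(n)\in\mathfrak s_\lambda$. Thus $v\in\mathcal H_\mu^{\lambda,s\lambda}$. ◊

## 6. Kirillov–Reshetikhin characters at level $\ell$

### 6.1. Positivity, symmetry and periodicity

**Theorem 6.1.1.** *Let $\lambda$ be a non-zero dominant coweight, let $\ell\ge1$, and let $s\in\Sigma_\lambda$ be non-negative. The image $\overline Q_\lambda(s)$ of $\operatorname{ch}E_\lambda(s)$ in the level $\ell$ fusion ring has the following properties.*

1. *If $s\le\ell$, it is non-zero, and the coefficient of $[\mu]$ in it is the non-negative integer $\dim\mathcal H_\mu^{\lambda,s\lambda}$.*
2. *If $s\le\ell$, then $\overline Q_\lambda(\ell-s)=z_\lambda\overline Q_\lambda(s)^*$. In particular, $\overline Q_\lambda(\ell)=[z_\lambda\cdot0]$.*
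3. *If $\ell<s<\ell+h^\vee$, then $\overline Q_\lambda(s)=0$.*
4. *$\overline Q_\lambda(s+\ell+h^\vee)=\sigma_\lambda\,z_\lambda\overline Q_\lambda(s)$.*

*Proof.* Part (1) is theorem 4.2.1 together with proposition 5.2.

By (1) and proposition 5.1, $\overline Q_\lambda(\ell-s)=(z_\lambda^{-1}\overline Q_\lambda(s))^*$. By lemma 2.2.2, this equals $z_\lambda\overline Q_\lambda(s)^*$. Since $E_\lambda(0)=\mathbb C$, part (2) follows.

Part (4) is corollary 3.3.2. If $\ell<s<\kappa$, then $-h^\vee<s-\kappa<0$, so $Q_\lambda(s-\kappa)=0$ by proposition 3.3.1. Corollary 3.3.2, which holds for negative arguments too, now gives (3). ◊

Write $\overline Q^{(a)}_m=\pi_\ell(Q^{(a)}_m)$, and let $z_a$ and $\sigma_a$ stand for $z_\lambda$ and $\sigma_\lambda$ when $\lambda=\lambda_a^\vee$. By theorem 3.2.2 and corollary 3.2.3, the case $\lambda=\lambda_a^\vee$, $s=m/t_a$ of the theorem is the conjecture of [Le2].

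**Corollary 6.1.2.** *For every simple Lie algebra, every node $a$ and every level $\ell\ge1$, the class $\overline Q^{(a)}_m$ is a non-zero, non-negative combination of the $[\mu]$ when $0\le m\le t_a\ell$. Moreover,*

$$\begin{aligned}\overline Q^{(a)}_{t_a\ell-m}&=z_a\big(\overline Q^{(a)}_m\big)^*&&\text{for }0\le m\le t_a\ell,\\ \overline Q^{(a)}_m&=0&&\text{for }t_a\ell<m<t_a(\ell+h^\vee),\\ \overline Q^{(a)}_{m+t_a(\ell+h^\vee)}&=\sigma_a\,z_a\overline Q^{(a)}_m&&\text{for }m\ge0.\end{aligned}$$

*Remark.* Formula (3.3.1) also shows that the sequence $m\mapsto Q^{(a)}_m$ is annihilated by $\prod_{\nu\in\Pi(\lambda_a^\vee)}(\Delta-e^\nu)$, where $\Delta$ is the shift $m\mapsto m+t_a$. It therefore satisfies a linear recurrence with coefficients in $R(G)$. The existence of such recurrences was proved in [Le3], except at some nodes of $E_7$ and $E_8$.

### 6.2. Quantum dimensions

**Theorem 6.2.1.** *The Kuniba–Nakanishi–Suzuki conjecture (1.2) holds for every simple Lie algebra and every level $\ell\ge1$. The numbers $D^{(a)}_m$, $0\le m\le t_a\ell$, form a positive solution of the level $\ell$ restricted $Q$-system.*

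*Proof.* We evaluate corollary 6.1.2 at $y_0$. Each $[\mu](y_0)$ is positive, so $D^{(a)}_m>0$ for $0\le m\le t_a\ell$. Quantum dimensions are preserved by $*$ and by $Z$, which gives the first line of (1.2). In particular $D^{(a)}_{t_a\ell}=D^{(a)}_0=1$. The third line is immediate, and (1.1) holds for the $D^{(a)}_m$ because evaluation is a ring homomorphism.

It remains to prove the second line. Put $N=t_a\ell$ and let $1\le m<N$. Since $C_{ba}/C_{ab}=t_b/t_a$, each factor in the last term of (1.1) has the form $Q^{(b)}_n$ with $0\le n\le t_b\ell$. That term therefore has positive quantum dimension, and

$$\big(D^{(a)}_m\big)^2>D^{(a)}_{m-1}D^{(a)}_{m+1}.$$

The ratios $r_m=D^{(a)}_{m+1}/D^{(a)}_m$, for $0\le m<N$, are thus strictly decreasing. By symmetry, $r_mr_{N-1-m}=1$. If $m<\lfloor N/2\rfloor$, then $m<N-1-m$, so $r_m>r_m^{-1}$ and $r_m>1$. ◊

### 6.3. Appendix: the exceptional groups

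The table lists the data entering corollary 6.1.2, in Bourbaki's numbering of the nodes. The sign $\sigma_a$ is determined by the parity of the coefficient of $\alpha_a$ in $2\rho$. At the nodes not listed, $t_a=1$, $\sigma_a=1$ and $z_a=1$.

| $G$ | $h^\vee$ | $t_a\neq1$ | $\overline Q^{(a)}_{t_a\ell}\neq[0]$ | $\sigma_a=-1$ |
|---|---|---|---|---|
| $E_6$ | 12 | none | $[\ell\lambda_1]$ for $a=1,5$; $[\ell\lambda_6]$ for $a=3,6$ | none |
| $E_7$ | 18 | none | $[\ell\lambda_7]$ for $a=2,5,7$ | $a=2,5,7$ |
| $E_8$ | 30 | none | none | none |
| $F_4$ | 9 | $t_3=t_4=2$ | none | none |
| $G_2$ | 4 | $t_1=3$ | none | none |

For example, take $G_2$ at level one, so that $\mathcal A_1=\{0,\lambda_1\}$. The sequence $\overline Q^{(1)}_m$ has period $15$. It begins with $[0],[\lambda_1],[\lambda_1],[0]$, and these are followed by eleven zeros. Equation (1.1) for $a=m=1$ becomes the Fibonacci rule $[\lambda_1]^2=[\lambda_1]+[0]$.

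## References

[AK] E. Ardonne, R. Kedem, *Fusion products of Kirillov–Reshetikhin modules and fermionic multiplicity formulas*, J. Algebra 308 (2007), 270–294.

[CW] S. Cautis, H. Williams, *Cluster theory of the coherent Satake category*, J. Amer. Math. Soc. 32 (2019), 709–778.

[Ch] V. Chari, *On the fermionic formula and the Kirillov–Reshetikhin conjecture*, Int. Math. Res. Not. (2001), 629–654.

[CG] N. Chriss, V. Ginzburg, *Representation Theory and Complex Geometry*, Birkhäuser, 1997.

[DK] P. Di Francesco, R. Kedem, *Proof of the combinatorial Kirillov–Reshetikhin conjecture*, Int. Math. Res. Not. (2008).

[FJKLM] B. Feigin, M. Jimbo, R. Kedem, S. Loktev, T. Miwa, *Spaces of coinvariants and fusion product I*, Duke Math. J. 125 (2004), 549–588.

[FL] G. Fourier, P. Littelmann, *Weyl modules, Demazure modules, KR-modules, crystals, fusion products and limit constructions*, Adv. Math. 211 (2007), 566–593.

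[Gl] A.-S. Gleitz, *On the KNS conjecture in type E*, Ann. Comb. 18 (2014), 617–643.

[He] D. Hernandez, *The Kirillov–Reshetikhin conjecture and solutions of T-systems*, J. Reine Angew. Math. 596 (2006), 63–87.

[Jo] A. Joseph, *A decomposition theorem for Demazure crystals*, J. Algebra 265 (2003), 562–578.

[Ka] V. Kac, *Infinite Dimensional Lie Algebras*, 3rd edition, Cambridge University Press, 1990.

[KMM] Y. Kawamata, K. Matsuda, K. Matsuki, *Introduction to the minimal model problem*, Adv. Stud. Pure Math. 10 (1987), 283–360.

[Ki] A. N. Kirillov, *Identities for the Rogers dilogarithm function connected with simple Lie algebras*, J. Soviet Math. 47 (1989), 2450–2459.

[KM] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge University Press, 1998.

[Ku1] S. Kumar, *Kac–Moody Groups, their Flag Varieties and Representation Theory*, Birkhäuser, 2002.

[Ku2] S. Kumar, *Conformal Blocks, Generalized Theta Functions and the Verlinde Formula*, Cambridge University Press, 2022.

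[Kun] A. Kuniba, *Thermodynamics of the $U_q(X_r^{(1)})$ Bethe ansatz system with $q$ a root of unity*, Nucl. Phys. B 389 (1993), 209–244.

[KNS] A. Kuniba, T. Nakanishi, J. Suzuki, *T-systems and Y-systems in integrable systems*, J. Phys. A 44 (2011), 103001.

[LLM] V. Lakshmibai, P. Littelmann, P. Magyar, *Standard monomial theory for Bott–Samelson varieties*, Compositio Math. 130 (2002), 293–318.

[Le1] C.-h. Lee, *A proof of the KNS conjecture: $D_r$ case*, J. Phys. A 46 (2013), 165201.

[Le2] C.-h. Lee, *Positivity and periodicity of Q-systems in the WZW fusion ring*, Adv. Math. 311 (2017), 532–568.

[Le3] C.-h. Lee, *Linear recurrence relations in Q-systems via lattice points in polyhedra*, Transform. Groups 24 (2019), 429–466.

[Nak] H. Nakajima, *t-analogs of q-characters of Kirillov–Reshetikhin modules of quantum affine algebras*, Represent. Theory 7 (2003), 259–274.

[Nao] K. Naoi, *Tensor products of Kirillov–Reshetikhin modules and fusion products*, Int. Math. Res. Not. (2017), 5667–5709.

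[Te] C. Teleman, *Lie algebra cohomology and the fusion rules*, Comm. Math. Phys. 173 (1995), 265–311.

[TL] V. Toledano Laredo, *Positive energy representations of the loop groups of non simply connected Lie groups*, Comm. Math. Phys. 207 (1999), 307–339.

[Zh] X. Zhu, *An introduction to affine Grassmannians and the geometric Satake equivalence*, IAS/Park City Math. Ser. 24 (2017), 59–154.
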